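\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\jp}[1]{\langle #1\rangle}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{cond}[thm]{Condition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\title[Localization and mode locking]{Localization and mode locking for $2D$-electromagnetic potentials asymptotically homogeneous of degree zero}
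\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the spectral type of a charged particle in the plane in electromagnetic potentials asymptotically homogeneous of degree zero, with no restriction on the flux or the energy. Outside a set of Hausdorff dimension zero, a reduced classical flow either has an attractor or repeller, or is quasi-periodic and Diophantine. The energies of the first kind form an essential support of the absolutely continuous spectrum. On those of the second kind the spectral measure is always zero-dimensional. It is pure point, with rapidly decreasing eigenfunctions, once a Coulomb tail is added whose charge avoids a set of dimension zero. For almost every decaying perturbation there is no singular continuous spectrum at all. This answers a question of Cornean, Herbst and Skibsted on the low energy spectrum for a sign-definite field $r^{-1}b(\theta)$. For generic $b$ the mobility edge of Miller and Simon breaks up into infinitely many: absolutely continuous bands are dense, and almost surely the eigenvalues are dense in a Cantor set of positive measure.
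\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and results}

We study a particle of unit mass and charge in the plane. At infinity the magnetic field behaves like $r^{-1}b(\theta)$ and the electric potential like $V(\theta)$. Here $(r,\theta)$ are polar coordinates, and $b,V$ are smooth real functions on $\T=\R/2\pi\Z$. The limiting classical Hamiltonian is
\[
h=\tfrac12(\xi-\mathbf a)^2+V,\qquad \mathbf a=b(\theta)(-\sin\theta,\cos\theta).
\]
We call $H=\frac12(-i\nabla-A)^2+U$ on $L^2(\R^2)$ \emph{admissible} if $A$ and $U$ are smooth and real and, for some $\delta\in(0,1]$ and all multi-indices $\beta$,
\[
|\partial^\beta(A-\mathbf a)|+|\partial^\beta(U-V)|=O(r^{-\delta-|\beta|})\quad\text{as }r\to\infty .
\]
The spectrum of $H$ below $\min V$ is discrete.

For radial fields, where $b$ is constant and $V=0$, Miller and Simon \cite{MS} separated variables and found dense point spectrum in $[0,b^2/2]$ and absolutely continuous spectrum above. Cornean, Herbst and Skibsted \cite{CHS1} treated non-constant $b<0$. They proved asymptotic completeness above a threshold $E_d>0$, where the classical orbits approach logarithmic spirals. In \cite{CHS2} they allowed for zeros of $b$ and for a potential $V$, under various conditions on the dynamics. They point out there that the nature of the spectrum below $E_d$ is unknown for non-constant $b<0$, and that little is known at low energies when $b$ has zeros and the flux does not vanish.

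The later works we know of do not settle this. In \cite{AHK} eigenvalues are excluded above a threshold. In \cite{CHSW} the spreading of wave packets is bounded for non-radial perturbations of radial fields of slower decay, and the spectral type is left open.

We shall treat all energies, under the following standing assumption. It holds trivially if $b$ has no zeros.

\begin{cond}\label{cond}
The functions $b$ and $V'$ have no common multiple zero.
\end{cond}

\subsection{Results in classical mechanics}
Let $\rho$ and $\eta$ be the radial and the angular component of the velocity, so that $h=\frac12(\eta^2+\rho^2)+V(\theta)$. In the time $\tau=\int r^{-1}dt$, Hamilton's equations reduce to the flow
\begin{equation}\label{flow}
\theta'=\eta,\qquad \eta'=-(\eta+b)\rho-V'(\theta),\qquad \rho'=(\eta+b)\eta
\end{equation}
on $M=\T\times\R^2$, together with $r'=r\rho$; see \cite[Section 2]{CHS2}. Put $M_E=\{z\in M\,|\,h(z)=E\}$. We divide $[\min V,\infty)$ into three sets, which depend only on $b$ and $V$.
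\begin{itemize}
\item $E\in\cA$ if $E$ is not a critical value of $V$ and the flow on $M_E$ has a hyperbolic sink, source or closed orbit.
\item $E\in\cD$ if $E>\max V$ and the flow on the torus $M_E$ is smoothly conjugate to a linear flow with Diophantine frequency vector.
\item $\cN$ consists of the remaining energies.
\end{itemize}
Throughout, dimension means Hausdorff dimension and $|S|$ is Lebesgue measure.

\begin{prop}\label{class}
The set $\cA$ is open, $\cD$ is a Borel set, and $\cN$ has dimension zero. Every open interval which meets $\cD$ does so in a set of positive measure.
\end{prop}

\subsection{Results in quantum mechanics}
A \emph{tempered solution} at energy $E$ is a solution of $(H-E)u=0$ with $\jp x^{-s}u\in L^2$ for some $s$, where $\jp x=(1+|x|^2)^{1/2}$.

\begin{thm}[Spectral supports]\label{thmA}
Let $H$ be admissible.
\begin{enumerate}[\normalfont i)]
\item For a Borel set $S$, the absolutely continuous part of $1_S(H)$ is nonzero if and only if $|S\cap\cA|>0$.
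\item For all $E\in\cD$ outside a set of dimension zero, every tempered solution is a Schwartz function. The spectral measure of $H$ on $\R\setminus\cA$ is carried by a set of dimension zero.
\end{enumerate}
\end{thm}

\begin{thm}[Localization]\label{thmB}
Let $H$ be admissible and $H_\lambda=H+\lambda\jp x^{-1}$.
\begin{enumerate}[\normalfont i)]
\item For all $\lambda\in\R$ outside a set of dimension zero, every tempered solution for $H_\lambda$ at every $E\in\cD$ is a Schwartz function. In particular the spectrum of $H_\lambda$ in $\cD$ is pure point.
\item For almost all $\lambda$ we have $1_{\cN}(H_\lambda)=0$, and the eigenvalues of $H_\lambda$ in $\cD$ are dense in $\cD$.
\end{enumerate}
\end{thm}

To complete the picture in $\cA$ we also vary the potential in the open unit disc $\Omega$. Fix real functions $W_j\in C^\infty(\R^2)$, $j\geq1$, supported in $\overline\Omega$, with $W_1>0$ in $\Omega$ and $\sum_j\|W_j\|_{C^k}<\infty$ for all $k$. We require their span to be uniformly dense in the real continuous functions on $\overline\Omega$ which vanish on $\partial\Omega$. Let $\lambda,\omega_1,\omega_2,\dots$ be independent and uniformly distributed in $[-1,1]$, and put $W_\omega=\sum_j\omega_jW_j$.

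\begin{thm}[Almost sure spectral type]\label{thmC}
Let $H$ be admissible. Almost surely $H_\lambda+W_\omega$ has no singular continuous spectrum. Its spectrum is purely absolutely continuous in $\cA$ and pure point outside $\cA$. Its eigenvalues in $[\min V,\infty)$ form a dense subset of $\cD$, and the corresponding eigenfunctions are Schwartz functions.
\end{thm}

For example, if $V=0$ and $b$ has zeros, all simple, then there is a sink at every energy. So $\cA=(0,\infty)$, and the positive spectrum is almost surely purely absolutely continuous, whatever the flux.

\subsection{The sign-definite case}
The next result describes the regime left open in \cite{CHS1,CHS2}.

\begin{thm}\label{thmD}
Suppose $V=0$ and $b<0$.
\begin{enumerate}[\normalfont i)]
\item We have $(E_d,\infty)\subseteq\cA$ and $\cD\subseteq(0,E_d)$. The set $\cD$ accumulates at both $0$ and $E_d$; in particular $|\cD|>0$.
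\item For a residual set of negative $b\in C^\infty(\T)$, the set $\cA$ is dense in $(0,\infty)$ and $\overline{\cD}$ is a Cantor set of positive measure.
\item If $r^{-1}b=-Q(x)^{-1/2}$ for a positive definite quadratic form $Q$, then $\cA=(E_d,\infty)$. Conversely, for each $d$ there is $\epsilon>0$ with the following property. If $b^{-2}$ is a trigonometric polynomial of degree at most $d$, $\|b+1\|_\infty<\epsilon$ and $\cA=(E_d,\infty)$, then $b$ is of this form.
\end{enumerate}
\end{thm}

Thus for generic $b<0$ every admissible $H$ has $\sigma_{ac}(H)=[0,\infty)$, in contrast with the radial case. There are infinitely many absolutely continuous bands below $E_d$, coming from the intervals on which a rotation number locks at a rational value. Between them, almost surely, the eigenvalues are dense in a Cantor set of positive measure. The picture of Miller and Simon survives, almost surely, for the fields whose level curves are centered ellipses.

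Some limitations should be noted. For an individual $H$ we prove zero-dimensionality on $\cD$, not pure point spectrum. The exceptional set in Theorem \ref{thmB} ii) cannot be removed; see Proposition \ref{sharp}. We do not discuss limiting absorption or asymptotic completeness, and we do not know whether the converse in Theorem \ref{thmD} iii) holds for all smooth $b$.

\subsection{Related works and organization of paper}
For pseudodifferential operators of order zero, attractors were linked to absolutely continuous spectrum in \cite{CS,CdV2}, using Mourre theory and a global assumption on the flow. For internal waves, \cite{CL} bounds the spectral measure near Diophantine energies; in that model such energies are never eigenvalues.

Section \ref{sec:class} proves Proposition \ref{class}. The monotonicity used there underlies the Melnikov integral in \cite[Appendix A]{CHS2} and is familiar in contact topology \cite{Gi}. The metric statements on circle maps go back to \cite{He,Ts,Gr}; we include short proofs. Section \ref{sec:prel} collects standard facts.

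The main step is in Section \ref{sec:bar}, where we cut off tempered solutions along the invariant tori with errors $O(r^{-\infty})$. This is related to quantum normal forms at KAM tori \cite{CdV1,Po}. We work at a single energy and remove the obstructions by a trace identity. Section \ref{sec:loc} deduces localization by eliminating double resonances, an idea from the theory of random operators \cite{FMSS,SW}.

Section \ref{sec:ac} produces absolutely continuous spectrum from a single attractor, by a variant of the Putnam--Kato argument \cite[Theorem XIII.28]{RS}. Section \ref{sec:pure} proves Theorem \ref{thmC}, in the spirit of \cite{JL} and of the Fermi golden rule \cite{AHS}. Section \ref{sec:sign} proves Theorem \ref{thmD}.

\section{Classical mechanics}\label{sec:class}

Let $X$ be the vector field \eqref{flow}. The Hamilton field of $h$ is $\{h,\cdot\}=r^{-1}X+\rho\partial_r$, and Liouville measure is $r\,dr\,d\theta\,d\eta\,d\rho$. Suppose $E>\min V$ is not a critical value of $V$. Then $M_E$ is a torus if $E>\max V$, and a union of spheres otherwise. With respect to the area $dz=d\theta\,d\eta\,d\rho/dh$ on $M_E$ we have $\operatorname{div}X=-\rho$.

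\subsection{Monotonicity in the energy}
The form $\vartheta=d\rho-(b+\eta)d\theta$ satisfies
\[
\vartheta(X)=0,\qquad L_X\vartheta=dh-\rho\,\vartheta .
\]
Let $z_\epsilon(\tau)$ be a smooth family of orbits for the fields $b+\epsilon\gamma$, with energies $E_\epsilon$. At $\epsilon=0$ put $Y=\partial_\epsilon z_\epsilon$, $\dot E=\partial_\epsilon E_\epsilon$ and $r=\exp\int_0^\tau\rho$. The $\epsilon$-derivative of $X$ is $\gamma(\eta\partial_\rho-\rho\partial_\eta)$, whence
\begin{equation}\label{var}
\frac{d}{d\tau}\big(r\,\vartheta(Y)\big)=r\big(\dot E+\gamma(\theta)\eta\big).
\end{equation}

\begin{lemma}\label{mono}
A compact arc or closed curve in $M_{E_0}$ transversal to $X$ extends to a transversal surface in $M$, with coordinates $s$ and $E=h$, in which every return map $f_E(s)$ obeys $\partial_sf_E>0$ and $\partial_Ef_E>0$. The multiplier of a closed orbit is $\exp(-\oint\rho\,d\tau)$.
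\end{lemma}

\begin{proof}
The form $\vartheta$ is proportional to $dh$ only where $X=0$. Hence it does not vanish on the tangent of the curve, and we orient the curve so that it is positive. Extend the curve to a transversal surface, and take $s$ constant along the integral curves of $\ker\vartheta$ in that surface. Then $\vartheta=g\,ds$ there, with $g>0$. Integrating \eqref{var} with $\gamma=0$ up to the return time $T$ gives
\[
r(T)\,g(f_E(s),E)\,\partial_sf_E=g(s,E),\qquad r(T)\,g(f_E(s),E)\,\partial_Ef_E=\int_0^Tr\,d\tau .\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{class}}
Hyperbolic orbits persist, so $\cA$ is open. The critical values of a smooth function of one variable form a set of dimension zero \cite[3.4.3]{Fe}. In particular we may discard those of $V$.

\smallskip\noindent{\bf Step I} (fixed points). At a fixed point $\eta=0$, $b\rho+V'=0$ and $\rho\neq0$. The linearization on $M_E$ has trace $-\rho$ and determinant $\kappa=b'\rho+b^2+V''$. Where $b\neq0$, the energy of the fixed point is $e(\theta)=V+(V')^2/(2b^2)$, and $e'=-\rho\kappa/b$. So $\kappa=0$ only at critical values of $e$. By Condition \ref{cond} there are finitely many angles with $b=V'=0$, and at each of them $\kappa$ vanishes for at most one $\rho$.

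Hence, outside a set of energies of dimension zero, all fixed points are non-degenerate. The components of $M_E$ have non-negative Euler characteristic. So if there is a fixed point, there is one with $\kappa>0$. It is a sink or a source, and $E\in\cA$.

\smallskip\noindent{\bf Step II} (closed orbits). Near a closed orbit, Lemma \ref{mono} shows that the equation $f_E(s)=s$ defines a smooth graph $E=e(s)$. The multiplier is $1$ exactly where $e'(s)=0$. Countably many such graphs account for all closed orbits. So outside a set of energies of dimension zero, the existence of a closed orbit implies $E\in\cA$.

\smallskip\noindent{\bf Step III} (the remaining energies). Suppose $M_{E_0}$ contains neither fixed points nor closed orbits. Then it is a torus, and some closed transversal meets every orbit \cite[Section 14.2]{KH}. For $E$ in a compact interval $J$ around $E_0$ we obtain lifts $f_E$ of diffeomorphisms of $\R/\Z$, with $\partial_Ef_E\geq c>0$. Their rotation number $\alpha(E)$ is continuous and non-decreasing. It suffices to consider the interiors of countably many such intervals.

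Let $\alpha=\alpha(E)$ be irrational and $|q\alpha-p|$ small. The function $f_E^q(s)-s-p$ has no zero, and its mean with respect to an invariant probability measure is $q\alpha-p$. So its modulus is at most $|q\alpha-p|$ somewhere. Since $\partial_Ef^q_E\geq c$, a zero appears when $E$ is moved by at most $|q\alpha-p|/c$. Thus
\begin{equation}\label{close}
E\text{ is within }|q\alpha-p|/c\text{ of an endpoint of the interval }\alpha^{-1}(p/q).
\end{equation}
For each $q$ there are $O(q)$ such endpoints. If $\alpha$ is a Liouville number, then for every $k$ we have $|q\alpha-p|<q^{-k}$ for infinitely many $q$. These energies therefore form a set of dimension at most $2/k$ for every $k$.

If $\alpha$ is Diophantine, then $f_E$ is smoothly conjugate to a rotation by the Herman--Yoccoz theorem \cite{Yo}. The return time is then smoothly cohomologous to a constant, so $E\in\cD$. Conversely, $E\in\cD$ implies that $\alpha(E)$ is Diophantine. Hence $\cD$ is a Borel set and $\cN$ has dimension zero.

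Finally let $E\in\cD$. By \eqref{close}, $\alpha$ is not constant in any interval $J'$ around $E$. The smooth conjugacy gives $|\alpha(E')-\alpha(E)|\leq C_E|E'-E|$, and the same holds at every point of $\cD\cap J'$. So $\alpha$ maps null subsets of $\cD\cap J'$ to null sets. Since $\alpha(\cD\cap J')$ contains all Diophantine numbers of an interval, $|\cD\cap J'|>0$. \qed

\subsection{Invariant tori}
Let $E\in\cD$. The flow on $M_E$ preserves a smooth positive density $m\,dz$, so that $Xm=\rho m$. Consequently $I=r/m$ is conserved on the energy shell $\Sigma_E=\R_+\times M_E$. In the coordinates $(I,z)$ the Hamilton field is $(Im)^{-1}X$, and the Liouville measure of the shell is $I\,dI\,m^2dz$. Fourier series in the linearizing coordinates give the following.

\begin{lemma}\label{cohom}
Let $g\in C^\infty(\Sigma_E)$ be supported in $\{1\leq I\leq2\}$, and suppose that $\bar g(I):=\int g(I,z)\,m^2dz$ vanishes for all $I$. Then $\{h,c\}=g$ has a smooth solution $c$ on $\Sigma_E$, supported in $\{1\leq I\leq2\}$, which depends linearly and continuously on $g$.
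\end{lemma}

\section{Preliminaries}\label{sec:prel}

We shall use the following standard facts about an admissible $H$.

\begin{enumerate}[(P1)]
\item For bounded intervals $J$ we have $\|g\,1_J(H)\|_{HS}\leq C_J\|g\|_{L^2}$, by the diamagnetic inequality. The Dirichlet realization of $H$ on an open subset of $\{|x|<R\}$, $R\geq1$, has at most $C_TR^2$ eigenvalues below $T$.
\item There is a measure $\mu$ equivalent to the spectral measure of $H$, and for $\mu$-almost every $E$ a non-empty family of nonzero tempered solutions $u_{E,j}$, such that
\[
\|1_S(H)\varphi\|^2=\int_S\sum_j|\langle u_{E,j},\varphi\rangle|^2d\mu(E)
\]
for compactly supported $\varphi\in L^2$; see \cite{PSW}.
\item A nonzero solution of $(H-E)u=0$ in a connected open set does not vanish on any non-empty open subset. With (P2) this shows that if $1_S(H)$ vanishes on $L^2(\Omega)$, then $1_S(H)=0$.
\item If $W\geq0$ is bounded, then for Borel sets $S$
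\[
\int_{-T}^T\|1_S(H+tW)W^{1/2}\varphi\|^2dt\leq C_T|S|\,\|\varphi\|^2 ;
\]
see \cite[Section 4]{CH}.
\end{enumerate}

We denote the Weyl symbol of $H$ by $\bar h=\frac12(\xi-A)^2+U$.

\begin{lemma}\label{wkb}
Suppose $y_0\neq0$, $h(y_0,\xi_0)=E$ and $\partial_\xi h(y_0,\xi_0)\neq0$. Let $a\in C_0^\infty(\R^4)$ equal $1$ near $(y_0,\xi_0)$, and let $A_N$ have Weyl symbol $a(x/N,\xi)$. For large $N$ there are normalized $\varphi_N$, supported in $\{N/C\leq|x|\leq CN\}$, with
\[
\|(H-E)\varphi_N\|+\|A_N\varphi_N-\varphi_N\|\leq C/N .
\]
\end{lemma}

\begin{proof}
Near $y_0$ the functions $\bar h(Ny,\xi)$ converge to $h$ in $C^\infty$. The method of characteristics gives real solutions of $\bar h(Ny,\nabla S_N)=E$ in a fixed neighborhood of $y_0$, which converge in $C^\infty$ and satisfy $\nabla S_N(y_0)\to\xi_0$. Take $\varphi_N=N^{-1}g(x/N)e^{iNS_N(x/N)}$, where $g\in C_0^\infty$ is normalized and supported close to $y_0$.
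\end{proof}

\section{Cutting off solutions at Diophantine energies}\label{sec:bar}

For $E\in\cD$, no classical orbit crosses a torus $\{I=\mathrm{const}\}$. The following is a quantum version of this fact.

\begin{prop}\label{barrier}
Let $E\in\cD$ and let $u$ be a tempered solution at energy $E$. There is $\sigma\in(0,1)$ such that for every $K$ there are $u_N\in C_0^\infty(\R^2)$, for real $N\geq1$, with
\[
u_N=u\ \text{ for }|x|\leq\sigma N,\qquad u_N=0\ \text{ for }|x|\geq N/\sigma,\qquad \|(H-E)u_N\|\leq C_KN^{-K}.
\]
\end{prop}

We put $x=Ny$ and $\hbar=1/N$. In this section $\Op$ is the semiclassical Weyl quantization in $y$ and $\#$ is the corresponding product. We write $S(\cdot)$ for the usual semiclassical symbol classes \cite[Chapter 7]{DS}.

Extend $1/m$ to a smooth positive function $w$ on $M$ which equals $1$ for large $|\xi|$. Put $I(y,\xi)=|y|w$ and $\cK=\{1\leq I\leq2\}$. Let $\chi$ be smooth, equal to $1$ on $(-\infty,1]$, strictly decreasing on $[1,2]$ and equal to $0$ on $[2,\infty)$. Put $c_0=\chi(I)$.

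Choose $\sigma$ and $\zeta\in C_0^\infty(\{\sigma<|y|<1/\sigma\})$ such that $\zeta=1$ near the annulus $\{1/\max w\leq|y|\leq2/\min w\}$. Choose a real $\tilde\zeta\in C_0^\infty(\R^2\setminus\{0\})$ equal to $1$ near $\supp\zeta$, and put
\[
p_0=\tfrac12(\xi-\tilde\zeta\mathbf a)^2+\tilde\zeta V-E .
\]
Let $\mathcal L$ be the space of real symbols which are affine in $\xi$, with smooth coefficients supported in $\supp\tilde\zeta$. Near $\supp\zeta$,
\begin{equation}\label{resc}
H-E=\Op(p_0+\hbar^\delta\tilde p_\hbar),\qquad \tilde p_\hbar\text{ bounded in }\mathcal L .
\end{equation}

\subsection{A formal construction}

\begin{lemma}\label{formal}
Let $p_1\in\mathcal L$ and $p=p_0+\hbar p_1$. There are $c_k\in C_0^\infty(\R^4)$, $k\geq1$, and $q_k\in S(1)$, $k\geq0$, all supported in $\cK$, such that the formal series $c=\sum_{k\geq0}\hbar^kc_k$ and $q=\sum_{k\geq0}\hbar^kq_k$ obey
\begin{equation}\label{fe}
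p\#c-c\#p=\hbar\,q\#p .
\end{equation}
If $T\geq1$ and $p_1/T$ lies in a fixed bounded subset of $\mathcal L$, then every seminorm of $c_k$ and $q_k$ is $O(T^k)$.
\end{lemma}

\begin{proof}
Since $\{p_0,c_0\}=0$ on $\Sigma_E$, the quotient $q_0=-i\{p_0,c_0\}/p_0$ is smooth. It solves \eqref{fe} at order $\hbar$.

Let $k\geq1$ and suppose the terms with index less than $k$ have been found. With $c$ and $q$ truncated accordingly, the left side of \eqref{fe} minus the right side is $\hbar^{k+1}g_k+O(\hbar^{k+2})$. Here $g_k\in S(\jp\xi^2)$ is supported in $\cK$. We need to solve
\begin{equation}\label{step}
g_k-i\{p_0,c_k\}-q_kp_0=0 .
\end{equation}

\smallskip\noindent{\bf Step I}. We show that the averages $\bar g_k(I)$ of $g_k|_{\Sigma_E}$ vanish. Let $P$, $C$ and $C'$ be the quantizations of $p$ and of the truncated symbols $c$ and $c+\hbar q$. The operator $P$ is self-adjoint, and
\[
PC=C'P+\hbar^{k+1}G,
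\]
where $G$ has principal symbol $g_k$. By iteration, for $n\geq1$,
\begin{equation}\label{pow}
[P,C^n]=D_nP+\hbar^{k+1}G_n,\quad D_n=(C')^n-C^n,\quad G_n=\sum_{j=0}^{n-1}(C')^jGC^{n-1-j}.
\end{equation}
The symbols of $C^n$, $D_n$ and $G_n$ decay rapidly in $y$. Those of $D_n$ and $G_n$ have expansions in $\hbar$ whose coefficients are supported in $\cK$. The principal symbol of $G_n$ is $nc_0^{n-1}g_k$.

For $f\in C_0^\infty(\R)$, the operator $f(P)$ has a symbol in $S(\jp\xi^{-\infty})$ with an expansion in $\hbar$. The leading term is $f(p_0)$, and each further term is a finite combination of the $f^{(l)}(p_0)$ with coefficients independent of $f$; see \cite[Chapter 8]{DS}. On $\cK$ we have $dp_0\neq0$ where $|p_0|$ is small. So for $D=D_n$ or $G_n$, and $f$ supported near $0$, integration by parts gives
\[
(2\pi\hbar)^2\tr\big(Df(P)\big)\sim\sum_{j\geq0}\hbar^j\int f(t)\,v_j^D(t)\,dt .
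\]
The functions $v_j^D$ are smooth and independent of $f$, and $v_0^D(0)$ is the integral of the principal symbol of $D$ over $\Sigma_E$ with respect to Liouville measure.

Multiply \eqref{pow} by $f(P)$ and take the trace. The left side gives $0$ by cyclicity. As $f$ is arbitrary, the coefficient of $\hbar^{k+1}$ yields
\[
t\,v_{k+1}^{D_n}(t)+v_0^{G_n}(t)=0\quad\text{for $t$ near }0 .
\]
At $t=0$ this reads
\[
\int_1^2\chi(I)^{n-1}\,\bar g_k(I)\,I\,dI=0,\qquad n\geq1 .
\]
Since $\chi$ is injective on $[1,2]$, polynomials in $\chi$ are dense in $C([1,2])$. Hence $\bar g_k=0$.

\smallskip\noindent{\bf Step II}. By Lemma \ref{cohom} we can solve $\{p_0,c_k\}=-ig_k$ on $\Sigma_E$. Use $(I,z,p_0)$ as coordinates near $\Sigma_E$, and extend $c_k$ by multiplying with a fixed cutoff function of $p_0$. Then $c_k$ is supported in a fixed compact subset of $\cK$, and $q_k=(g_k-i\{p_0,c_k\})/p_0$ is smooth and solves \eqref{step}.

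The symbol $g_k$ is a finite sum of bidifferential expressions in one of $c_j,q_j$, $j<k$, and one of $p_0,p_1$. By induction its seminorms are $O(T^k)$. The same then holds for $c_k$ and $q_k$, which depend linearly and continuously on $g_k$.
\end{proof}

\subsection{Proof of Proposition \ref{barrier}}
For each $\hbar$ apply Lemma \ref{formal} with $T=\hbar^{\delta-1}$ and $p_1=T\tilde p_\hbar$. Then $p$ is the symbol in \eqref{resc}. Moreover $\hbar p_1=O(\hbar^\delta)$, while $\hbar^kc_k$ and $\hbar^kq_k$ are $O(\hbar^{k\delta})$. So every term of formal order $j$ in \eqref{fe} is $O(\hbar^{j\delta})$. Truncating $c$ and $q$ to $k<L$, we get
\[
p\#c-c\#p-\hbar\,q\#p=O(\hbar^{L\delta})\quad\text{in }S(\jp\xi^2).
\]
The symbol $c-\chi(|y|)$ has compact support, and $\zeta=1$ near the supports of this symbol and of $q$. Hence
\[
C_N=\chi(|y|)+\zeta\Op\big(c-\chi(|y|)\big)\zeta\quad\text{and}\quad Q_N=\zeta\Op(q)\zeta
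\]
differ from $\Op(c)$ and $\Op(q)$ by $O(\hbar^\infty)$. It follows that
\[
R_N=[H-E,C_N]-\hbar Q_N(H-E)
\]
has its kernel supported in $\supp\zeta\times\supp\zeta$, and has norm $O(\hbar^{L\delta})$ from the semiclassical Sobolev space of order $2$ to $L^2$.

Put $u_N=C_Nu$. It has the required support properties, and $(H-E)u_N=R_Nu$. By elliptic regularity, the Sobolev norm of $u$ near $\supp\zeta$ is $O(N^s)$ for a fixed $s$. We conclude by taking $L$ large. \qed

\section{Localization}\label{sec:loc}

For integers $N\geq2$, let $H_N^{\rm in}$ and $H_N^{\rm out}$ be the Dirichlet realizations of $H$ on $\{|x|<N^{1/4}\}$ and on $\{N^{1/2}<|x|<N^2\}$, respectively.

\begin{lemma}\label{double}
Suppose that at $E\in\cD$ there is a tempered solution $u$ which is not a Schwartz function. Then for every $K$ there are infinitely many $N$ such that both $H_N^{\rm in}$ and $H_N^{\rm out}$ have an eigenvalue within $N^{-K}$ of $E$.
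\end{lemma}

\begin{proof}
By elliptic regularity, $u$ does not decay rapidly in the $L^2$ sense. So for some $s$ we have $\|u\|_{L^2(N<|x|<2N)}\geq N^{-s}$ for infinitely many $N$. Let $N$ be one of these and large, and use Proposition \ref{barrier}.

The function $u_{N^{3/2}}-u_{N^{2/3}}$ is supported in the outer domain and equals $u$ for $N<|x|<2N$. So its norm is at least $N^{-s}$. The function $u_{N^{1/5}}$ is supported in the inner domain, and its norm is bounded below independently of $N$. Both functions are annihilated by $H-E$ up to an error which we can make smaller than any given power of $1/N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA} ii)]
By (P1), the operator $H_N^{\rm out}$ has $O(N^4)$ eigenvalues below a given $T$. The energies $E<T-1$ in Lemma \ref{double} lie, for infinitely many $N$, in a union of $O(N^4)$ intervals of length $2N^{-K}$. They form a set of dimension at most $5/K$ for every $K$. This proves the first statement.

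By (P2), the spectral measure on $\cD$ is carried by this set together with the countable set of eigenvalues. The rest of $\R\setminus\cA$ consists of $\cN$ and of $(-\infty,\min V)$, where the spectrum is discrete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
i) It suffices to consider $|\lambda|\leq T$ and $E\leq T$. Let $e_i^{\rm in}(\lambda)$ and $e_j^{\rm out}(\lambda)$ be the ordered Dirichlet eigenvalues for $H_\lambda$. By (P1), only $O(N^5)$ pairs $(i,j)$ are relevant. For $\lambda'>\lambda$ the min-max principle gives
\[
e_i^{\rm in}(\lambda')-e_i^{\rm in}(\lambda)\geq\frac{\lambda'-\lambda}{(1+N^{1/2})^{1/2}},\qquad
e_j^{\rm out}(\lambda')-e_j^{\rm out}(\lambda)\leq\frac{\lambda'-\lambda}{N^{1/2}} .
\]
So for large $N$ the difference $e_i^{\rm in}-e_j^{\rm out}$ increases at a rate of at least $\frac12N^{-1/4}$. The set where its modulus is at most $2N^{-K}$ is then an interval of length at most $8N^{1/4-K}$. The $\lambda$ which, for every $K$, belong to such an interval for infinitely many $N$ form a set of dimension zero. For all other $\lambda$, Lemma \ref{double} applied to $H_\lambda$ gives the claim on tempered solutions. Pure point spectrum follows from (P2).

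ii) Apply (P4) with $W=\jp x^{-1}$. Since $|\cN|=0$ and $W^{1/2}$ has dense range, $1_\cN(H_\lambda)=0$ for almost all $\lambda$.

Let $E\in\cD$ be a Lebesgue density point of $\cD$, and take $\varphi_N$ from Lemma \ref{wkb}. We have $\|(H_\lambda-E)\varphi_N\|\leq C/N$, uniformly in $|\lambda|\leq T$. So for a large fixed $L$ the intervals $J_N=[E-L/N,E+L/N]$ satisfy $\|1_{J_N}(H_\lambda)\varphi_N\|^2\geq1/2$. On the other hand $\|W^{-1/2}\varphi_N\|^2\leq CN$, so (P4) gives
\[
\int_{-T}^T\|1_{J_N\setminus\cD}(H_\lambda)\varphi_N\|^2d\lambda\leq CN|J_N\setminus\cD|\to0 .
\]
By Fatou's lemma, for almost all $\lambda$ we have $1_{J_N\cap\cD}(H_\lambda)\neq0$ for infinitely many $N$. By i), $E$ is then a limit of eigenvalues in $\cD$. By Proposition \ref{class}, some countable set of density points is dense in $\cD$.
\end{proof}

The following instability is of the kind found for rank one perturbations in \cite{Go,DMS}. It applies to the generic fields of Theorem \ref{thmD} ii).

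\begin{prop}\label{sharp}
If $\overline\cD$ is nowhere dense, then for a residual set of $\lambda$ the operator $H_\lambda$ has no eigenvalue in $\overline\cD$.
\end{prop}

\begin{proof}
Let $W=\jp x^{-1}$. Cover $L^2\setminus\{0\}$ by countably many closed balls $B$, on each of which $|\langle u,u'\rangle|$ and $|\langle u,Wu'\rangle|$ are bounded away from zero for $u,u'\in B$. Consider the pairs $(\lambda,E)\in\R\times\overline\cD$, with $|\lambda|,|E|\leq T$, for which $H_\lambda u=Eu$ has a solution in $B$. They form a compact set, since $B$ is weakly compact. Two such pairs obey
\[
(E'-E)\langle u,u'\rangle=(\lambda'-\lambda)\langle u,Wu'\rangle .
\]
So the corresponding set of $\lambda$ is compact and homeomorphic to a subset of $\overline\cD$. It is therefore nowhere dense.
\end{proof}

\section{Absolutely continuous spectrum}\label{sec:ac}

We use the Weyl calculus for the metric $g=\jp x^{-2}dx^2+d\xi^2$, see \cite[Sections 18.5 and 18.6]{Ho}. Put $\jp x_N=(N^2+|x|^2)^{1/2}$ and define the measures
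\[
\nu_N(S)=\|\jp x_N^{-3/2}1_S(H)\|_{HS}^2 .
\]
By (P1), $\nu_N(J)\leq C_J/N$ for bounded intervals $J$.

\begin{lemma}\label{putnam}
Let $E\in\cA$. There are $(y_0,\xi_0)$ and a real $a$ as in Lemma \ref{wkb} such that, for all large $N$ and all bounded Borel sets $S$,
\begin{equation}\label{put}
\|1_S(H)A_N\varphi\|^2\leq CN\big(|S|+\nu_N(S)\big)\|\varphi\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal O\subset M_E$ be a hyperbolic fixed point or closed orbit which is attracting. In the repelling case one changes the sign of the observable below.

For $T$ large, the function $\ell(z)=\int_0^T\dist(z(\tau),\mathcal O)^2d\tau$ is smooth near $\mathcal O$ in $M_E$. It vanishes only on $\mathcal O$, and $X\ell<0$ off $\mathcal O$. The mean $\bar\rho$ of $\rho$ over $\mathcal O$ is positive, by the formulas for the trace and the multiplier in Section \ref{sec:class}. Choose $w>0$ with $Xw+\rho w=\bar\rho w$ on $\mathcal O$.

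Extend $\ell$ and $w$ to a neighborhood of $\mathcal O$ in $M$. For $0<\epsilon'\ll\epsilon\ll1$, the subset $\{\ell\leq\epsilon,\ |h-E|\leq2\epsilon'\}$ of this neighborhood is compact. On it $Xw+\rho w>0$, and $X\ell<0$ where $\ell\geq\epsilon/2$.

Consider the observable
\[
\Phi_N=F_1(rw/N)\,F_2(\ell)\,F_3(\bar h),
\]
with smooth non-negative factors chosen as follows. The function $F_1$ increases from $0$ on $(-\infty,1]$ to $1$ on $[2,\infty)$, with $F_1'(3/2)>0$. The function $F_2$ decreases from $1$ on $(-\infty,\epsilon/2]$ to $0$ on $[\epsilon,\infty)$. The function $F_3$ equals $1$ near $E$ and is supported within $\epsilon'$ of $E$. We have
\[
\{\bar h,rw\}=Xw+\rho w+O(r^{-\delta}),\qquad r\{\bar h,\ell\}=X\ell+O(r^{-\delta}).
\]
Pick $(y_0,\xi_0)$ over a point of $\mathcal O$ where $\rho\neq0$, with $|y_0|w=3/2$. If $a$ is supported close to this point and $N$ is large, then for some $c>0$
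\[
s_N:=\{\bar h,\Phi_N\}-cN^{-1}a(x/N,\xi)^2\geq0 .
\]

On the supports of these symbols $\jp x$ and $\jp x_N$ are comparable. So, uniformly in $N$,
\[
\Phi_N\in S(\jp x^3\jp x_N^{-3}\jp\xi^{-2},g),\qquad N^{-1/2}a(x/N,\xi)\in S(\jp x\jp x_N^{-3/2},g).
\]
Let $B_N$ be the Weyl quantization of $\Phi_N$; it is uniformly bounded. The operator $i[H,B_N]-cN^{-1}A_N^2$ has symbol $s_N$ modulo $S(\jp x_N^{-3},g)$. After multiplication by $\jp x_N^{3/2}$ on both sides, its symbol is $\jp x_N^3s_N\in S(\jp x^2,g)$ modulo $S(1,g)$. The Fefferman--Phong inequality \cite[Theorem 18.6.8]{Ho} now gives
\[
i[H,B_N]\geq cN^{-1}A_N^2-C\jp x_N^{-3}.
\]

Let $S$ be a bounded interval. Subtracting its midpoint from $H$ shows that $\|1_S(H)[H,B_N]1_S(H)\|\leq|S|\,\|B_N\|$. Hence $\|A_N1_S(H)\|^2\leq CN(|S|+\nu_N(S))$. This proves \eqref{put} for intervals. Both sides of \eqref{put} are measures in $S$, so it holds in general.
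\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA} i)]
By part ii) there is no absolutely continuous spectrum outside $\cA$. Suppose $S\subseteq\cA$ has positive measure and carries no absolutely continuous spectrum. After removing a null set we may assume that $1_S(H)=0$.

Let $N$ run through the powers of $2$, and put $J_N(E)=[E-L/N,E+L/N]$ for an integer $L$. For bounded $J$, Fubini's theorem gives $\int_JN\nu_N(J_N(E))\,dE\leq C/N$, which is summable. So $N\nu_N(J_N(E))\to0$ for almost all $E$ and all $L$. Choose such an $E\in S$ which is also a density point of $S$.

Take $a$ from Lemma \ref{putnam} and $\varphi_N$ from Lemma \ref{wkb}, and write $J_N=J_N(E)$. For $L$ fixed large enough, and all large $N$,
\[
\tfrac12\leq\|1_{J_N}(H)A_N\varphi_N\|^2=\|1_{J_N\setminus S}(H)A_N\varphi_N\|^2\leq CN\big(|J_N\setminus S|+\nu_N(J_N)\big).
\]
The right side tends to $0$, a contradiction.
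\end{proof}

\section{Absence of singular spectrum in $\cA$}\label{sec:pure}

\begin{prop}\label{pure}
Let $H$ be admissible. For almost all $\omega$ the spectrum of $H+W_\omega$ in $\cA$ is purely absolutely continuous.
\end{prop}

\begin{proof}
Consider $G(z)=1_\Omega(H-z)^{-1}1_\Omega$ on $L^2(\Omega)$. By (P1) and \cite[Section 6.1]{Ya}, the compact operator $G=G(E+i0)$ exists as a norm limit for almost all $E$. The operator $\Gamma=\operatorname{Im}G\geq0$ gives the absolutely continuous spectral densities of the vectors in $L^2(\Omega)$. So by Theorem \ref{thmA} i) and (P3), $\Gamma\neq0$ for almost all $E\in\cA$. Call such energies good. For good $E$ put
\[
K_\omega=\ker(1+GW_\omega),\qquad Z_E=\{\omega\,|\,K_\omega\neq\{0\}\}.
\]

\smallskip\noindent{\bf Step I}. Fix a good $E$ and a vector $f$ with $\Gamma f\neq0$. Let
\[
L_\omega=\{v\,|\,(1+GW_\omega)v\in\C\,\Gamma f\}.
\]
If $y+W_\omega G^*y=0$, then $\langle G^*y,y\rangle$ is real, so $\Gamma y=0$. Thus $\Gamma f$ lies in the range of the Fredholm operator $1+GW_\omega$, and $\dim L_\omega=\dim K_\omega+1$.

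If $u\in K_{\omega'}$, then $\langle W_{\omega'}u,GW_{\omega'}u\rangle$ is real. So $\Gamma W_{\omega'}u=0$ and $G^*W_{\omega'}u=-u$. For $v\in L_\omega$ this gives $\langle W_{\omega'}u,v\rangle=-\langle W_{\omega'}u,GW_\omega v\rangle=\langle u,W_\omega v\rangle$. That is,
\begin{equation}\label{fgr}
\langle(W_{\omega'}-W_\omega)u,v\rangle=0\qquad\text{for }u\in K_{\omega'},\ v\in L_\omega .
\end{equation}
Finally $(H-E)G=(H-E)G^*=1$ in $\Omega$. Hence the elements of $L_\omega$ solve $(H+W_\omega-E)v=0$ in $\Omega$.

\smallskip\noindent{\bf Step II}. We show that the image of $Z_E$ under the projection which forgets $\omega_1$ is a null set.

Let $\omega\in Z_E$. Choose nonzero $u\in K_\omega$ and $v\in L_\omega$ with $\langle W_1u,v\rangle=0$, which is possible since $\dim L_\omega\geq2$. By (P3), $\bar uv\not\equiv0$. So $\langle W_ju,v\rangle\neq0$ for some $j\geq2$. Let $Z_{d,j}$ be the set of $\omega$ with $\dim K_\omega=d$ for which such a choice is possible with this $j$. These sets cover $Z_E$. They and their projections are analytic sets, hence measurable.

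Let $\omega\in Z_{d,j}$. Suppose that $\omega^n\in Z_{d,j}$ tends to $\omega$ and differs from it only in the coordinates $1$ and $j$, by $t_n$ and $s_n$. As the kernels have the same dimension, there are $u_n\in K_{\omega^n}$ with $u_n\to u$. Applying \eqref{fgr} with the vectors $u$ and $v$ of $L_\omega$ we get
\[
\begin{pmatrix}\langle W_1u_n,u\rangle&\langle W_ju_n,u\rangle\\ \langle W_1u_n,v\rangle&\langle W_ju_n,v\rangle\end{pmatrix}
\begin{pmatrix}t_n\\ s_n\end{pmatrix}=0 .
\]
The determinant tends to $\langle W_1u,u\rangle\langle W_ju,v\rangle\neq0$, so $\omega^n=\omega$ for large $n$. Thus $Z_{d,j}$ meets each plane parallel to the $(\omega_1,\omega_j)$-plane in a discrete, hence countable, set. Its projection meets each line parallel to the $\omega_j$-axis in a countable set, and is therefore null.

\smallskip\noindent{\bf Step III}. By Step II and Fubini's theorem, for almost all $(\omega_j)_{j\geq2}$ there is a Borel null set $S$ such that every $E\in\cA\setminus S$ is good and obeys $\omega\notin Z_E$ for all $\omega_1$. At such $E$,
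\[
1_\Omega(H+W_\omega-z)^{-1}1_\Omega=(1+G(z)W_\omega)^{-1}G(z)
\]
stays bounded as $z=E+i\epsilon\to E$. So the spectral measures of vectors in $L^2(\Omega)$ are absolutely continuous on $\cA\setminus S$. By (P3), the spectrum of $H+W_\omega$ is purely absolutely continuous there. The set $S$ does not depend on $\omega_1$. Hence (P4) with $W=W_1$, together with (P3), gives $1_S(H+W_\omega)=0$ for almost all $\omega_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
For each $\omega$ apply Theorem \ref{thmB} to $H+W_\omega$, and for each $\lambda$ apply Proposition \ref{pure} to $H_\lambda$. The events concerned are measurable. Indeed the spectral projections and their absolutely continuous parts depend measurably on the parameters, and the exceptional set in Theorem \ref{thmB} i) is defined by Borel conditions on Dirichlet eigenvalues. Fubini's theorem completes the proof.
\end{proof}

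\section{The sign-definite case}\label{sec:sign}

In this section $V=0$ and $b<0$. Write $(\eta,\rho)=v(\cos\psi,\sin\psi)$ with $v=\sqrt{2E}$, and put $\phi=\theta-\psi$. The velocity in the plane is then $\mathbf v(\phi)=v(-\sin\phi,\cos\phi)$, and
\[
\theta'=v\cos\psi,\qquad \psi'=v\cos\psi+b(\theta),\qquad \phi'=-b(\theta)>0 .
\]
So $\{\phi=0\}$ is a global section at every energy. Let $f_E$ be its return map, and let $\alpha(E)=\lim_{\tau\to\infty}\theta/\phi$ be the rotation number. On the section $\vartheta(\partial_\theta)=-b>0$. By Lemma \ref{mono}, the continuous function $\alpha$ is therefore non-decreasing.

\subsection{The rotation number}
We recall from \cite{CHS1}, see also \cite[Section 12]{CHS2}, that the equation $d\rho/d\theta=b+\eta$, with $\eta=\sqrt{2E-\rho^2}>0$, has a $2\pi$-periodic solution with $\int_0^{2\pi}\rho/\eta\,d\theta\neq0$ if and only if $E>E_d$.

\begin{proof}[Proof of Theorem \ref{thmD} i)]
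Such a solution is a hyperbolic closed orbit with $\alpha=1$. Conversely, on a closed orbit with $\alpha=1$ the lifted angle $\psi$ is periodic. Since $\psi'<0$ where $\cos\psi=0$, the sign of $\eta$ is constant on this orbit, and it is positive because $\theta$ increases by $2\pi$ over a period. So the hyperbolic closed orbits with $\alpha=1$ are exactly the solutions above.

Hence $(E_d,\infty)\subseteq\cA$, $\alpha=1$ on $[E_d,\infty)$, and $E_d\notin\cA$. Moreover $\alpha<1$ below $E_d$. Otherwise $\alpha=1$ on an interval below $E_d$, and by Proposition \ref{class} this interval would meet $\cA$.

We have $\alpha\to0$ as $E\to0$, since $|d\theta/d\phi|\leq v/\min|b|$. If $\alpha(E)=0$, then the lifted angle $\theta$ is periodic on some closed orbit. But $(\rho-\int_0^\theta b)'=\eta^2$, so $\eta\equiv0$ on this orbit, which is impossible. Thus $\alpha$ maps $(0,E_d)$ onto $(0,1)$. The claim follows, since $\cD$ is the preimage of the Diophantine numbers.
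\end{proof}

\subsection{Opening of bands}

\begin{lemma}\label{meln}
Suppose that $\alpha(E)=p/q$ and that the field $b$ has no hyperbolic closed orbit with rotation number $p/q$. Then all orbits of energy $E$ are closed. For $\tilde b$ near $b$ there is a unique energy $e(\tilde b,s)$ near $E$ at which the orbit through $(\theta,\phi)=(s,0)$ is closed with rotation number $p/q$. The function $e$ is smooth, and
\begin{equation}\label{mel}
\frac{d}{d\epsilon}\Big|_{\epsilon=0}e(b+\epsilon\gamma,s)=-\oint r\,\gamma(\theta)\,d\theta\Big/\oint r\,d\tau ,
\end{equation}
the integrals being taken over that orbit. The field $\tilde b$ has a hyperbolic closed orbit with rotation number $p/q$ and energy near $E$ whenever $e(\tilde b,\cdot)$ is not constant.
\end{lemma}

\begin{proof}
The local graphs from Step II in Section \ref{sec:class} have only critical points, so they are constant. Hence the periodic points of $f_E$ form a non-empty open and closed subset of the section, and $f_E^q$ is the identity. By Lemma \ref{mono} we have $\partial_Ef_E^q>0$. The implicit function theorem gives $e$, and the multiplier differs from $1$ where $\partial_se\neq0$. For the field $b$ all multipliers are $1$, so $r$ is periodic. Integrating \eqref{var} over a period gives \eqref{mel}.
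\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD} ii)]
Fix $p/q\in(0,1)$. The set of $b$ having a hyperbolic closed orbit with this rotation number is open, and we show that it is dense. Let $b$ lie outside it. By Lemma \ref{meln} it suffices to find $\gamma$ for which \eqref{mel} depends on $s$.

The right side of \eqref{mel} equals $-\int\gamma\,d\mu_s$ for a signed measure $\mu_s$ on $\T$. Up to a positive factor, the density of $\mu_s$ at an angle is the sum of $r\operatorname{sgn}\theta'$ over the passages of the orbit through this angle. It is smooth except at the turning angles, where $\eta=0$.

At a turning point, $\theta''=-b\rho$ and $r'=r\rho$ are nonzero and have the same sign. So the passage through a turning point with angle $\theta_0$ contributes $c\,(\pm(\theta-\theta_0))_+^{1/2}$ with $c>0$, plus a $C^1$ function. Such terms cannot cancel. Hence the density fails to be $C^1$ exactly at the finitely many turning angles of the orbit. But every angle is a turning angle of some orbit of energy $E$. So $\mu_s$ depends on $s$, as required.

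By Baire's theorem, for a residual set of $b$ each of the sets $\alpha^{-1}(p/q)$, $0<p/q<1$, meets $\cA$. An open interval in $(0,\infty)$ which is disjoint from $\cA$ would contain a point of $\cD$. Then $\alpha$ would be non-constant on it, and it would contain one of these sets. So $\cA$ is dense. The compact set $\overline\cD$ is disjoint from $\cA$, hence nowhere dense. By Proposition \ref{class} it has positive measure and no isolated points.
\end{proof}

\subsection{Elliptic fields}
The first part of the next proof uses the mechanism which makes the bicycle monodromy a M\"obius map, cf.\ \cite{LT}.

\begin{proof}[Proof of Theorem \ref{thmD} iii)]
Let $r^{-1}b=-Q(x)^{-1/2}$, and put $t=Q(x)^{1/2}$. With $\phi$ as time, and $Q(\cdot,\cdot)$ the associated bilinear form, the orbits obey the linear system
\[
\frac{dx}{d\phi}=t\,\mathbf v(\phi),\qquad\frac{dt}{d\phi}=Q(x,\mathbf v(\phi)).
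\]
It preserves the Lorentz form $t^2-Q(x)$, and $f_E$ is the action of its period map on the rays of the light cone. So $f_E$ is smoothly conjugate to a M\"obius transformation of the circle. Such a map has a hyperbolic periodic orbit only if it has a fixed point. Since $0<\alpha<1$ on $(0,E_d)$, we get $\cA=(E_d,\infty)$.

For the converse we first compute \eqref{mel} at $b=-1$. Let $n\geq2$ be an integer, $E=\frac12(1-n^{-2})$ and $\mu=\big(\frac{n-1}{n+1}\big)^{1/2}$. Identify $\R^2$ with $\C$. By substitution in $dx/d\tau=iv|x|e^{i\phi}$, with $\phi=\tau+\theta_0$, the orbits of energy $E$ are, up to dilation,
\[
x=e^{i\theta_0}\zeta^{n-1}(1+\mu\zeta)^2,\qquad \zeta=e^{i\tau/n}.
\]
They are closed, with rotation number $1-1/n$. On them $r=1+\mu^2+\mu(\zeta+\zeta^{-1})$ and $e^{i\theta}=e^{i\theta_0}\zeta^n(1+\mu\zeta)/(\zeta+\mu)$. For $k\geq1$, integration by parts gives
\[
\oint re^{ik\theta}d\theta=\frac{i\mu}{k}e^{ik\theta_0}\oint_{|\zeta|=1}\zeta^{nk-2}(\zeta^2-1)\Big(\frac{1+\mu\zeta}{\zeta+\mu}\Big)^kd\zeta .
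\]
The only pole in the disc is at $\zeta=-\mu$. Putting $\zeta=-\mu(1+t)$, we see that the integral is a nonzero multiple of the coefficient $P_k(n)$ of $t^{k-1}$ in
\[
(1+t)^{nk-2}\big(1-\mu^2(1+t)^2\big)\big(1-\mu^2(1+t)\big)^k .
\]
This coefficient is a rational function of $n$. We have $P_1=(1-\mu^2)^2$. For $k\geq3$, using that $\mu^2=0$ and $d\mu^2/dn=1/2$ at $n=1$, we find
\[
P_k'(1)=\frac{k}{k-1}-\frac k2-\frac k2\neq0 .
\]
So we can fix an integer $n\geq2$ such that $P_k(n)\neq0$ for all $1\leq k\leq d$ with $k\neq2$.

Now let $b_g=-(1+g)^{-1/2}$, where $g$ is a small real trigonometric polynomial of degree at most $d$. Write $g=g_0+g_1$, where $g_0$ contains the harmonics $0$ and $\pm2$. The field $b_{g_0}$ is of the elliptic form, so $e(b_{g_0},\cdot)$ is constant by the first part. Moreover
\[
e(b_g,\cdot)=e(b_{g_0},\cdot)+Lg_1+O(\|g\|\,\|g_1\|),
\]
where $Lg_1$ is given by \eqref{mel} with $\gamma=g_1/2$. As a function of $\theta_0$, the function $Lg_1$ is obtained by multiplying each harmonic of $g_1$ by a nonzero number. Its oscillation is therefore at least $c\|g_1\|$. So if $g$ is small and $g_1\neq0$, then $e(b_g,\cdot)$ is not constant. By Lemma \ref{meln} there is then a hyperbolic closed orbit with rotation number $1-1/n$, and its energy lies in $\cA\cap(0,E_d)$.
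\end{proof}

\begin{example}
Let $b=-1+\epsilon\cos\theta$ and $n\geq2$. Since $P_1(n)\neq0$, for all sufficiently small $\epsilon\neq0$ every admissible $H$ has a band of absolutely continuous spectrum below $E_d$, close to the energy $\frac12(1-n^{-2})$. For $n=2$ this energy is $3/8$.
\end{example}

\end{document}
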